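\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\begin{document}

\title{Balanced shifting preserves embeddability of $d$-complexes in the $2d$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\textbf{Abstract}
A $d$-dimensional simplicial complex is balanced if its vertices are coloured with
$d+1$ colours so that no face repeats a colour. Balanced shifting replaces such a
complex by a colour-shifted one with the same number of faces of each colour type.
Kalai, Nevo and Novik [Trans. Amer. Math. Soc. 368 (2016) 5515--5545] conjectured that
if a balanced $d$-complex embeds in the sphere $S^{2d}$, then its balanced shifting, in
any admissible order, does not contain the join of $d+1$ sets of three points. They
established the case $d=1$. We prove the conjecture for every $d \ge 1$ and for
arbitrary topological embeddings. It follows that the shifted complex also embeds in
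$S^{2d}$, and this characterizes the flag numbers of embeddable balanced complexes.
The main step is a quadratic identity in characteristic two.

\section{Introduction}

Let $K$ be a finite simplicial complex of dimension $d \ge 1$. It is \emph{balanced}
if its vertex set is partitioned into colour classes $V_0,\ldots,V_d$ so that every
face has at most one vertex in each class. We number the vertices of $V_i$ by
$1,\ldots,n_i$, and write a face with set of colours $T$ as a tuple $(a_i)_{i \in T}$.
The number of such faces is the \emph{flag number} $f_T(K)$. The complex is
\emph{colour-shifted} if decreasing an entry of a face always gives a face. Babson and
Novik~\cite{BN} associated with $K$ a colour-shifted complex $K^b$, its
\emph{balanced shifting}, which has the same flag numbers. It depends on a total order
of the vertices that extends the numbering of each class. The order is
\emph{admissible} if the vertices numbered $1$ or $2$ precede all the others.

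Van Kampen~\cite{vK} showed that the join $[3]^{*(d+1)}$ of $d+1$ sets of three points
does not embed in $S^{2d}$. For $d=1$ this complex is the graph $K_{3,3}$. Kalai, Nevo
and Novik~\cite{KNN} proved that the balanced shifting of a planar bipartite graph, in
an admissible order, contains no $K_{3,3}$. They conjectured that $K^b$ contains no
$[3]^{*(d+1)}$ whenever $K$ embeds topologically in $S^{2d}$, and observed that this
would give the Euler-type inequality $f_d \le 2f_{d-1}$ for the numbers of faces of
dimensions $d$ and $d-1$. The closest earlier result we know in higher dimensions is
that of Adiprasito~\cite{A}, who derived $f_d \le (d+2)f_{d-1}$, for all complexes with
a piecewise linear embedding in $S^{2d}$, from a hard Lefschetz theorem for spheres.

This note proves the conjecture of Kalai, Nevo and Novik in all dimensions. In fact,
we only need the van Kampen obstruction of $K$ to vanish modulo $2$. We also show that
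a colour-shifted complex without $[3]^{*(d+1)}$ embeds in $S^{2d}$. Hence the flag
numbers of the balanced $d$-complexes that embed in $S^{2d}$ are exactly those of these
colour-shifted complexes. In particular, if all $n_i \ge 2$, the largest possible number
of $d$-faces is $\prod_i n_i - \prod_i (n_i-2)$.

The conjecture amounts to the linear independence of the rows of a weighted incidence
matrix. We turn a linear dependence into a cycle on pairs of disjoint faces, and
evaluate van Kampen's obstruction on it. Over a field of rational functions of
characteristic two, the value cannot be zero. The idea of using such a field to make a
quadratic form anisotropic is due to Papadakis and Petrotou~\cite{PP}, who introduced
it for face rings of spheres. We do not need their theorem, or any Lefschetz theorem.

\section{Balanced complexes}

We begin with the matrix, and come to shifting afterwards. Let $X$ be the set of all
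tuples $a=(a_0,\ldots,a_d)$ with $1 \le a_i \le n_i$, so that the $d$-faces of $K$ form
a subset of $X$. Two tuples $a,b$ are \emph{disjoint} if $a_i \ne b_i$ for all $i$, and
we write $a \prec b$ if $a_i<b_i$ for all $i$. A \emph{line} in $X$ is obtained by
fixing all entries except one.

Take two indeterminates $s_{i,j}$ and $t_{i,j}$ for the vertex $j$ of colour $i$. The
matrix $R(K)$ has a row for each $d$-face of $K$, and two columns for each
$(d-1)$-face $\rho$. If $\rho$ is obtained from $a$ by removing its vertex of colour
$i$, the entries of row $a$ in these two columns are $s_{i,a_i}$ and $t_{i,a_i}$. All
other entries are zero. For $d=1$ this is the bipartite $(2,2)$-rigidity matrix
of~\cite{KNN}.

Write $\mathbb{F}_2$ for the field with two elements. For disjoint $d$-faces $a,b$, let
$I(a,b) \in \mathbb{F}_2$ be $1$ if $a \prec b$ or $b \prec a$, and $0$ otherwise. We
say that $K$ is \emph{unobstructed} if there are elements $J(\rho,b) \in \mathbb{F}_2$,
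one for each $(d-1)$-face $\rho$ and each $d$-face $b$ disjoint from $\rho$, such that
\begin{equation}
\label{vk}
I(a,b) = \sum_{\rho \subset a} J(\rho,b) + \sum_{\rho \subset b} J(\rho,a)
\end{equation}
for all disjoint $d$-faces $a,b$ of $K$. This says precisely that the van Kampen
obstruction of $K$ is zero modulo $2$. The first lemma is classical~\cite{vK,S}, and we
recall its proof.

\begin{lem}
\label{lem1}
If $K$ embeds topologically in $S^{2d}$, then $K$ is unobstructed.
\end{lem}

\noindent \textbf{Proof: }
Since $d<2d$, the embedding misses a point, so $K$ embeds in $\mathbb{R}^{2d}$. The
images of disjoint faces are at positive distance from each other. A close enough
approximation therefore gives a piecewise linear map $g_0 : K \to \mathbb{R}^{2d}$, in
general position, under which disjoint faces have disjoint images.

Next, place the vertices along the moment curve in $\mathbb{R}^{2d}$, first those of
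$V_0$ in order, then those of $V_1$, and so on. Let $g_1$ be the linear extension to
$K$. Any $2d+2$ points of this curve have a unique affine dependence up to scaling,
and its coefficients alternate in sign. So the images of disjoint $d$-faces $a,b$ meet
exactly when their vertices alternate along the curve, and then they cross in one
interior point. With our placement this happens exactly when $I(a,b)=1$.

Join $g_0$ to $g_1$ by a piecewise linear homotopy $g_\tau$ in general position. Let
$J(\rho,b)$ be the parity of the finite number of triples
$(x,y,\tau) \in \rho \times b \times [0,1]$ with $g_\tau(x)=g_\tau(y)$. For disjoint
$d$-faces $a,b$, the solutions of the same equation in $a \times b \times [0,1]$ form a
compact $1$-manifold. It has no endpoints with $\tau=0$, it has $I(a,b)$ endpoints with
$\tau=1$, and its other endpoints are counted by the right side of~(\ref{vk}). The
total number of endpoints is even.
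\hfill $\Box$

\medskip

Let $\mathcal{F}$ be the field of rational functions in the indeterminates $t_{i,j}$
over $\mathbb{F}_2$. For a function $w : X \to \mathcal{F}$, define
\[
z(a,b) = w(a)\,w(b) \prod_{i=0}^{d} (t_{i,a_i}+t_{i,b_i}).
\]
This is symmetric in $a$ and $b$. Because the characteristic is two, it vanishes unless
$a$ and $b$ are disjoint.

\begin{lem}
\label{lem2}
If the sum of $w$ over every line in $X$ is zero, then
\begin{equation}
\label{id}
\sum_{a \prec b} z(a,b) = \sum_{a \in X} w(a)^2 \prod_{i=0}^{d} t_{i,a_i}.
\end{equation}
The right side is non-zero unless $w=0$.
\end{lem}

\noindent \textbf{Proof: }
Let $U_i$ be the space of vectors in $\mathcal{F}^{n_i}$ whose entries add up to zero.
Consider the two bilinear forms on $U_i$ given by
\[
\beta_i(u,v) = \sum_{j<k} (t_{i,j}+t_{i,k})\,u_j v_k,
\qquad
\gamma_i(u,v) = \sum_{j} t_{i,j}\,u_j v_j .
\]
The form $\gamma_i$ is symmetric. So is $\beta_i$, since
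\[
\beta_i(u,v)+\beta_i(v,u) = \sum_{j,k} (t_{i,j}+t_{i,k})\,u_j v_k = 0.
\]
Here the terms with $j=k$ are zero, and the last equality uses
$\sum_j u_j = \sum_k v_k = 0$. Moreover,
\[
\beta_i(u,u) = \sum_j t_{i,j}\,u_j \sum_{k \ne j} u_k
= \sum_j t_{i,j}\,u_j^2 = \gamma_i(u,u).
\]

The functions on $X$ with zero line sums form the space
$U = U_0 \otimes \cdots \otimes U_d$. On this space, let
$\beta = \beta_0 \otimes \cdots \otimes \beta_d$ and
$\gamma = \gamma_0 \otimes \cdots \otimes \gamma_d$. The two sides of~(\ref{id}) are
$\beta(w,w)$ and $\gamma(w,w)$. By the last calculation, they agree when $w$ is a pure
tensor. Both forms are symmetric, so in characteristic two the maps
$w \mapsto \beta(w,w)$ and $w \mapsto \gamma(w,w)$ are additive. Every element of $U$
is a sum of pure tensors, and~(\ref{id}) follows.

For the last assertion, clear denominators so that each $w(a)$ is a polynomial over
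$\mathbb{F}_2$. All exponents in $w(a)^2$ are even. Thus, in each monomial of the term
indexed by $a$, the indeterminates with odd exponent are exactly
$t_{0,a_0},\ldots,t_{d,a_d}$. Different terms have no monomial in common, and so they
cannot cancel.
\hfill $\Box$

\begin{thm}
\label{thm1}
Let $K$ be an unobstructed balanced $d$-complex. If $s_{i,j}$ and $t_{i,j}$ are given
real values that are algebraically independent over $\mathbb{Q}$, then the rows of
$R(K)$ are linearly independent.
\end{thm}

\noindent \textbf{Proof: }
First put all $s_{i,j}=1$ and regard $R(K)$ as a matrix over $\mathcal{F}$. Let $w$
give the coefficients of a linear combination of its rows that equals zero. Extend $w$
by zero to all of $X$. For every line $L$ along which the $i$th entry varies, we have
\begin{equation}
\label{stress}
\sum_{a \in L} w(a) = 0
\qquad \mbox{and} \qquad
\sum_{a \in L} t_{i,a_i}\,w(a) = 0.
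\end{equation}
Indeed, if the fixed entries of $L$ form a face, these are the equations given by its
two columns. Otherwise $w$ vanishes on $L$.

Let $\rho$ be a $(d-1)$-face that misses the colour $i$, and let $b$ be a $d$-face. The
tuples containing $\rho$ form a line, so~(\ref{stress}) gives
\begin{equation}
\label{cycle}
\sum_{a \supset \rho} z(a,b)
= w(b) \prod_{l \ne i} (t_{l,\rho_l}+t_{l,b_l})
\sum_{a \supset \rho} (t_{i,a_i}+t_{i,b_i})\,w(a) = 0.
\end{equation}
Now multiply~(\ref{vk}) by $z(a,b)$, and add over all unordered pairs of disjoint
$d$-faces of $K$. Since $z$ is symmetric and vanishes on all other pairs of tuples, we
obtain
\[
\sum_{a \prec b} z(a,b) = \sum_{\rho,\,b} J(\rho,b) \sum_{a \supset \rho} z(a,b).
\]
The right side is zero by~(\ref{cycle}). Lemma~\ref{lem2} now shows that $w=0$.

So some square submatrix that uses all the rows has non-zero determinant over
$\mathcal{F}$. The corresponding minor of $R(K)$ is an integer polynomial in the
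$s_{i,j}$ and $t_{i,j}$. It stays non-zero after putting $s_{i,j}=1$ and reducing
modulo $2$, so it is not the zero polynomial. Therefore it does not vanish at
algebraically independent real values.
\hfill $\Box$

\medskip

We now recall how $K^b$ is defined~\cite{BN,KNN}. For each colour $i$, choose a real
$n_i \times n_i$ matrix $G_i$, with all the entries of these matrices algebraically
independent over $\mathbb{Q}$. Fix a set $T$ of colours. Each tuple $c=(c_i)_{i \in T}$
with $1 \le c_i \le n_i$ defines a function
\[
\theta_c(a) = \prod_{i \in T} G_i(c_i,a_i)
\]
on the faces $a$ of $K$ with set of colours $T$. Regard the tuples as sets of vertices,
and say that $c$ precedes $c'$ if the least vertex of their symmetric difference lies
in $c$. Then $c$ is a face of $K^b$ if and only if $\theta_c$ is not a linear
combination of the functions defined by the tuples that precede it. Babson and Novik
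proved that $K^b$ is a colour-shifted simplicial complex, and that $f_T(K^b)=f_T(K)$
for every $T$.

\begin{thm}
\label{thm2}
Let $K$ be a balanced $d$-complex that embeds topologically in $S^{2d}$, or, more
generally, is unobstructed. For any admissible order, every $d$-face of $K^b$ has an
entry equal to $1$ or $2$. In particular, $K^b$ does not contain $[3]^{*(d+1)}$.
\end{thm}

\noindent \textbf{Proof: }
By Lemma~\ref{lem1}, $K$ is unobstructed in both cases. Let $Y$ be the set of tuples
in $X$ with an entry equal to $1$ or $2$. If some $n_i \le 2$ then $Y=X$, so for the
first assertion we may assume that all $n_i \ge 3$. The order is admissible, so the
tuples in $Y$ precede those in $X \setminus Y$. It is therefore enough to show that the
$\theta_c$ with $c \in Y$ span all real functions on the $d$-faces of $K$.

Suppose $w$ is a function on the $d$-faces with $\sum_a w(a)\theta_c(a)=0$ for all
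$c \in Y$, and extend it by zero to $X$. Fix a colour $i$ and a value
$c_i \in \{1,2\}$, and let the other entries of $c$ vary freely. The tensor product of
the matrices $G_l$ with $l \ne i$ is invertible. Hence
\[
\sum_{a \in L} G_i(c_i,a_i)\,w(a) = 0
\]
for every line $L$ along which the $i$th entry varies. Thus the rows of $R(K)$, with
$s_{i,j}=G_i(1,j)$ and $t_{i,j}=G_i(2,j)$, add up to zero when weighted by $w$.
Theorem~\ref{thm1} gives $w=0$, as required.

In a copy of $[3]^{*(d+1)}$ inside a balanced $d$-complex, vertices in different
triples are adjacent. So each triple lies in a colour class of its own. The largest
vertices of the triples then form a $d$-face that is not in $Y$. Hence $K^b$ contains
no such copy.
\hfill $\Box$

\medskip

The condition found in Theorem~\ref{thm2} is also sufficient for an embedding.

\begin{lem}
\label{lem3}
A balanced $d$-complex in which every $d$-face has an entry equal to $1$ or $2$ embeds
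in $S^{2d}$.
\end{lem}

\noindent \textbf{Proof: }
Let $e_0,\ldots,e_d$ be the standard basis of $\mathbb{R}^{d+1}$. Let $W$ be the
quotient of $\mathbb{R}^{d+1} \times \mathbb{R}^{d+1}$ by the span of
$(0,\,e_0+\cdots+e_d)$, so that $W$ has dimension $2d+1$. Put $\epsilon_1=-1$, and
$\epsilon_j=1$ for $j \ge 2$. Send the vertex $j$ of colour $i$ to the class of
$(\epsilon_j e_i,\,j e_i)$, and extend linearly over each face. The first component of
an image point is never zero, so we can project radially to a sphere $S^{2d}$ in $W$.
By compactness, it suffices to show that the resulting map is injective.

Suppose two points have the same image. Let the first have barycentric coordinate
$\lambda_i$ at a vertex $a_i$ of colour $i$, and let the second have coordinate $\mu_i$
at a vertex $b_i$ of colour $i$. Zero coordinates are allowed. The first components
show that the vectors $\lambda$ and $\mu$ are proportional, and hence equal. They also
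show that $\epsilon_{a_i}=\epsilon_{b_i}$ whenever $\lambda_i>0$. The second components
show that $\lambda_i(a_i-b_i)$ has the same value $\kappa$ for every $i$. If
$\kappa=0$, the two points coincide. Otherwise we may assume that $\kappa>0$. Then
every $\lambda_i$ is positive, so $a$ is a $d$-face, and $a_i>b_i$ for every $i$. Since
$\epsilon_{a_i}=\epsilon_{b_i}$, we get $b_i \ge 2$ and $a_i \ge 3$ for every $i$. This
contradicts the hypothesis.
\hfill $\Box$

\begin{thm}
\label{thm3}
If a balanced $d$-complex embeds in $S^{2d}$, then so does its balanced shifting in any
admissible order. An array $(f_T)$ gives the flag numbers of a balanced $d$-complex that
embeds in $S^{2d}$ if and only if it gives those of a colour-shifted balanced
$d$-complex in which $(3,\ldots,3)$ is not a face. For colour classes of sizes
$n_0,\ldots,n_d \ge 2$, the maximum number of $d$-faces of a balanced complex that
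embeds in $S^{2d}$ is
\[
\prod_{i=0}^{d} n_i - \prod_{i=0}^{d} (n_i-2).
\]
\end{thm}

\noindent \textbf{Proof: }
A colour-shifted complex omits $(3,\ldots,3)$ exactly when each of its $d$-faces has an
entry equal to $1$ or $2$. Since shifting preserves flag numbers, the first two
statements follow from Theorem~\ref{thm2} and Lemma~\ref{lem3}. The displayed number
counts the tuples in $X$ with an entry equal to $1$ or $2$. It is an upper bound by
Theorem~\ref{thm2}. The complex generated by all these tuples attains it, by
Lemma~\ref{lem3}.
\hfill $\Box$

\medskip

For $d=1$ the last formula is Euler's bound $2(n_0+n_1)-4$ for planar bipartite graphs.
The minor found in the proof of Theorem~\ref{thm1} is non-zero modulo $2$, so
Theorem~\ref{thm2} also holds for shifting over a field of characteristic two. The
argument says nothing about odd characteristic. It also starts from a linear dependence
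among the $d$-faces without locating a small subcomplex that fails to embed. For
$d=1$ one can always find a subdivision of $K_5$ or $K_{3,3}$. We do not know a similar
description of the minimal dependent complexes when $d \ge 2$.

\end{document}
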